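\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\B{\mathrm B}
\def\D{\mathcal D}
\def\RR{\mathcal R}
\def\CC{\mathcal C}
\def\ZZ{\mathcal Z}
\def\S{\mathcal S}
\def\lc{\lesssim}
\def\la{\lessapprox}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\rank{\operatorname{rank}}
\def\inn#1#2{\langle #1,#2\rangle}

\begin{document}

\title[Bochner--Riesz means on quantum tori]{Sharp estimates of Bochner--Riesz means on higher-dimensional quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L52, 46L51; Secondary 42B15, 47B10}
\keywords{Bochner--Riesz means, quantum tori, Schur multipliers, local smoothing, hairbrush argument}

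\begin{abstract}
We prove the Bochner--Riesz conjecture on every quantum torus of dimension $d\ge6$ for $\max\{p,p'\}\ge 2(d+2)/d$. In the scalar theory this is the range given by bilinear restriction. Our bounds are completely bounded and uniform in the deformation. They follow from a local smoothing estimate for oscillatory Schur multipliers, which we prove by applying a hairbrush inequality to the columns and to the rows of one matrix.
\end{abstract}

\maketitle

\section{Introduction and main results}

The Bochner--Riesz means of order $\lambda>0$ on $\T^d$ are the Fourier multipliers $\B_R^\lambda$ with symbols $(1-|m|^2/R^2)_+^\lambda$, $R>0$. The central problem about them is the following.

\begin{conj}
Let $\lambda>0$ and $1\le p<\infty$. The means $\B_R^\lambda$ are uniformly bounded on $L_p$ if and only if $\lambda>d|\frac1p-\frac12|-\frac12$.
\end{conj}

Necessity is due to Herz \cite{Her}, and the case $d=2$ to Carleson and Sj\"olin \cite{CS}. In higher dimensions, the Stein--Tomas theorem and an argument of Fefferman \cite{Fef} give the range $\max\{p,p'\}\ge2(d+1)/(d-1)$. Lee \cite{Lee} reached $\max\{p,p'\}\ge2(d+2)/d$ by means of Tao's bilinear restriction theorem \cite{Tao}. In 2026 OpenAI released proofs of the scalar conjecture for $d=3$ \cite{OAI} and of the stronger local smoothing conjecture in all dimensions; see \cite{Tem} for the statement of the latter. None of these sufficiency theorems is used below.

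Let $\theta$ be a real skew-symmetric $d\times d$ matrix. The quantum torus $\T^d_\theta$ is the von Neumann algebra generated by unitaries $U_1,\dots,U_d$ with $U_kU_j=e^{2\pi i\theta_{kj}}U_jU_k$, in the representation given by the canonical trace $\tau$. Here $\tau(U^m)=0$ for $m\ne0$, where $U^m=U_1^{m_1}\cdots U_d^{m_d}$. For $f\in L_p(\T^d_\theta)$ put
\[
\B_R^\lambda(f)=\sum_{m\in\Z^d}\Big(1-\frac{|m|^2}{R^2}\Big)_+^\lambda\hat f(m)U^m,\qquad \hat f(m)=\tau((U^m)^*f).
\]

Chen, Xu and Yin \cite{CXY} introduced these means and proved their boundedness for $\lambda>(d-1)|\frac1p-\frac12|$. Lai \cite{Lai} proved the conjecture on $\T^2_\theta$ and left the higher-dimensional case open. More recently, Lai \cite{Lai2} obtained weak type $(1,1)$ at $\lambda=\frac{d-1}2$, and Lai and Liu \cite{LL} proved operator-valued local smoothing in the plane. De la Salle \cite{dlS} related the Schur multiplier form of such problems to the Kakeya conjecture and to higher rank lattices. These papers contain no sharp $L_p$ bound for the means when $d\ge3$, $1<p<\infty$ and $p\neq2$.

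Set
\[
\lambda_d(p)=\max\Big\{d\Big|\frac1p-\frac12\Big|-\frac12,\ \frac{d-2}2\Big|\frac1p-\frac12\Big|\Big\}.
\]
The first term is the maximum exactly when $\max\{p,p'\}\ge2(d+2)/d$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $d\ge6$, $1\le p<\infty$ and $\lambda>\lambda_d(p)$. Then
\[
\sup_{R>0}\|\B_R^\lambda(f)\|_{L_p(\T^d_\theta)}\le C_{d,p,\lambda}\|f\|_{L_p(\T^d_\theta)}
\]
for every $\theta$, and $\B_R^\lambda(f)\to f$ in $L_p(\T^d_\theta)$ as $R\to\infty$. The same constant works for $f$ with matrix coefficients of any size.

If $\max\{p,p'\}\ge2(d+2)/d$, the condition on $\lambda$ is also necessary, for every $\theta$. Thus the conjecture holds on $\T^d_\theta$ in this range.
\end{theorem}

This does not settle the whole conjecture on quantum tori. We do not reach the conjectured order when $2<\max\{p,p'\}<2(d+2)/d$, and we make no claim for $d=3,4,5$.

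Theorem \ref{t:main} is deduced from an estimate for finite matrices. Let $\phi$ be a smooth real function on $\R^n$ such that
\begin{equation}\label{e:phi}
\|\nabla^2\phi(\xi)+\mathrm{Id}\|\le\tfrac12\qquad(\xi\in\R^n).
\end{equation}
Let $X,Y$ be finite sets, each of whose elements is given a position in $[0,1)^n$. Different elements may have the same position, and we use one letter for an element and its position. For an $X\times Y$ matrix $A$ define
\[
W_tA=\big[e^{it\phi(x-y)}A_{xy}\big]_{x\in X,\,y\in Y}.
\]

\begin{theorem}\label{t:LS}
Let $n\ge5$, $2\le p<\infty$, $L\ge1$ and $\eps>0$. Then
\[
\Big(\frac1L\int_0^L\|W_tA\|_p^p\,dt\Big)^{1/p}\le C_{\phi,p,\eps}\,L^{\lambda_{n+1}(p)+\eps}\|A\|_p,
\]
where $\|\cdot\|_p$ is the Schatten norm. The constant does not depend on $X$ or $Y$.
\end{theorem}

We outline the proof. If $y$ stays in a cube of side $T^{-1/2}$, the phase is essentially linear in $y$ for a time $T$. The columns of $W_tA$ then behave like straight tubes. A version of Wolff's hairbrush argument \cite{Wol} bounds the overlap of these columns by the concentration of a test matrix on blocks of rows. The same holds with rows and columns exchanged. The hairbrush only sees blocks of side at most $T^{-1/2}$, but an orthogonality argument shows that passing to larger blocks costs $n-1$ powers of the ratio, not $n$. With this gain the two hairbrush inequalities form a closed system, from which the unknown concentration parameters cancel. A Whitney decomposition in time plays the part of Wolff's two-ends reduction. The hypothesis $n\ge5$ enters only in solving the resulting system.

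Section \ref{s:2} collects elementary tools. The hairbrush inequality and the comparison of block sizes are proved in Section \ref{s:3}. Theorem \ref{t:LS} is proved in Section \ref{s:4} and Theorem \ref{t:main} in Section \ref{s:5}.

\textbf{Notation.} Inner products are linear in the first variable, and $\inn AB=\tr(B^*A)$ for matrices. In Sections \ref{s:2}--\ref{s:4}, $L\ge4$ is a power of $2$ and $\eps>0$ is small and fixed. We write $a\lc b$ if $a\le Cb$, where $C$ may depend on $\phi$ and $\eps$ but not on $L$, $X$ or $Y$. We write $a\la b$ if $a\lc L^{C\eps}b$ with $C$ depending only on $n$. The symbols $r,r',r_0,r_1,\rho$ denote dyadic numbers in $(0,1]$. For an interval $I$, $2I$ is the concentric interval of twice the length.

\section{Preliminaries and some lemmas}\label{s:2}

\subsection{Row and column blocks}
Functions of the position act as diagonal matrices. With $H_y(x)=\phi(x-y)$, the $y$-th column of $W_tA$ is $(W_tA)_y=e^{itH_y}A_y$. Each $W_t$ is unitary for $\|\cdot\|_2$. Transposition replaces $\phi$ by $\phi(-\,\cdot)$ and preserves \eqref{e:phi}. So every statement about columns has a counterpart for rows.

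Let $\D_r$ be the set of dyadic cubes of side $r$ in $[0,1)^n$. For a square matrix $K$ put $E_r(K)=\sum_{\sigma\in\D_r}\chi_\sigma K\chi_\sigma$. This map preserves positivity and the trace, and it contracts every Schatten norm. For an $X\times Y$ matrix $B$ put
\[
\RR_r(B)=\sum_{\sigma\in\D_r}\|\chi_\sigma B\|_4^4=\|E_r(BB^*)\|_2^2,\qquad
\CC_r(B)=\sum_{\kappa\in\D_r}\|B\chi_\kappa\|_4^4,
\]
and $\ZZ_r=\RR_r+\CC_r$. If $K\ge0$ and $r'\le r$, then $E_r(K)\le(r/r')^nE_{r'}(K)$ by the Cauchy--Schwarz inequality. Pairing this with $E_r(K)$ gives the second inequality in
\begin{equation}\label{e:triv}
\ZZ_{r'}(B)\le\ZZ_r(B)\le(r/r')^n\ZZ_{r'}(B).
\end{equation}

\subsection{Separation of variables}
Call a family $(m_a)$ of smooth functions on $\R^k$ \emph{bounded} if its derivatives of each order, including order zero, are bounded on bounded sets uniformly in $a$. Multiplying by a cutoff and expanding in a Fourier series, we obtain on any fixed bounded set
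\begin{equation}\label{e:sep}
m_a(\zeta)=\sum_{\mu\in c\Z^k}c_\mu(a)e^{i\mu\cdot\zeta},\qquad \sup_a|c_\mu(a)|\le w_\mu .
\end{equation}
Here and below, $(w_\mu)$ denotes a fixed summable sequence, independent of all parameters.

\begin{lemma}\label{l:osc}
Let $(\Psi_y)$ be a bounded family of real functions on $\R^n$, and let the points $\zeta(x)$ lie in a fixed bounded set. Then for $s\in\R$,
\[
\big\|[e^{is\Psi_y(\zeta(x))}A_{xy}]\big\|_\infty\lc(1+|s|)^{n/2}\|A\|_\infty .
\]
In particular, $\|W_tA\|_p\lc(1+|t|)^{n/2}\|A\|_p$ for $1\le p\le\infty$.
\end{lemma}

\begin{proof}
Sort the rows according to which cube of side $(1+|s|)^{-1}$ contains $\zeta(x)$. On the cube with centre $\zeta_0$, the functions $e^{is\Psi_y}$ form a bounded family in the variable $(1+|s|)(\zeta-\zeta_0)$. By \eqref{e:sep}, the corresponding block of rows has norm $\lc\|A\|_\infty$. There are $O((1+|s|)^n)$ blocks, and the squared norm of the matrix is at most the sum of their squared norms. The last assertion follows by duality and interpolation.
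\end{proof}

\subsection{Orthogonality}
The functions in the next lemma take values in a Hilbert space.

\begin{lemma}\label{l:orth}
{\rm(i)} Let $w\ge0$ be integrable, with $\hat w$ supported in the ball of radius $\beta$ about the origin. Let $f_j$ be finite sums of exponentials. Suppose that for each $j$, at most $D$ of the $f_{j'}$ have a frequency within $\beta$ of a frequency of $f_j$. Then
\[
\int w\Big\|\sum_jf_j\Big\|^2\le D\sum_j\int w\|f_j\|^2 .
\]

{\rm(ii)} Let $Z\ge1$. Let $\varsigma$ be a positive measure on $\{z\in\R^n:|z|\lc Z\}$ which gives mass $O(1)$ to each unit ball. If the points $\xi_j$ are $c/Z$-separated and lie in a fixed bounded set, then
\[
\int\Big\|\sum_je^{iz\cdot\xi_j}v_j\Big\|^2d\varsigma(z)\lc Z^n\sum_j\|v_j\|^2 .
\]
\end{lemma}

\begin{proof}
For (i), expand the square and apply the Cauchy--Schwarz inequality to the terms that do not vanish.

For (ii), the sum $g$ satisfies $g=g*\psi$ for a fixed even Schwartz function $\psi$. Hence $\|g\|^2\lc\|g\|^2*|\psi|$. Moreover,
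\[
\varsigma*|\psi|(z)\lc(1+|z|/Z)^{-n-1}\lc w(z/Z)
\]
for a fixed integrable $w\ge0$ with $\hat w$ compactly supported. Now apply (i).
\end{proof}

\section{Noncommutative Kakeya type estimates}\label{s:3}

\subsection{The hairbrush inequality}
Fix $y_0\in[0,1)^n$ and put $\xi(x)=-\nabla\phi(x-y_0)$. By \eqref{e:phi}, $\xi$ is a bi-Lipschitz diffeomorphism of $\R^n$. Let $1\le T\le L$, and let $\omega$ be a unit vector. We consider columns $y$ for which there is a number $0<u_y\lc1$ with
\begin{equation}\label{e:ray}
|y-y_0|\lc T^{-1/2},\qquad |y-y_0-u_y\omega|\lc T^{-1}.
\end{equation}
For such $y$, Taylor's formula gives
\begin{equation}\label{e:lin}
H_y=H_{y_0}+u_y\,\omega\cdot\xi+e_y .
\end{equation}
The functions $Te_y$ form a bounded family, both in the variable $x$ and in the variable $\xi$.

The first lemma is a form of C\'ordoba's planar estimate \cite{Cor}.

\begin{lemma}\label{l:cor}
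Let $\|A\|_\infty\le2$, and let $I\subset[0,L]$ be an interval of length $T$. Let $Y_\omega$ be a set of columns satisfying \eqref{e:ray}. Then for all $\eta\in\R$ and all scalars $c_y$,
\[
\int_I\Big\|\sum_{y\in Y_\omega}c_ye^{-it\eta u_y}(W_tA)_y\Big\|^2dt\lc T(L/T)^n\log L\sum_y|c_y|^2 .
\]
\end{lemma}

\begin{proof}
For $\delta=2^j/T$ with $j\ge1$, let $\Sigma_\delta$ be the set of rows with $\delta/2<|\omega\cdot\xi(x)-\eta|\le\delta$. Let $\Sigma_{1/T}$ be the set of rows with $|\omega\cdot\xi(x)-\eta|\le1/T$. Only $O(\log L)$ of these sets are nonempty, so it is enough to treat one of them, $\Sigma=\Sigma_\delta$.

Partition $\R$ into intervals $J$ of length $(T\delta)^{-1}$ with centres $u_J$. Let $Y_J=\{y\in Y_\omega:u_y\in J\}$. For $x\in\Sigma$ and $y\in Y_J$, the time frequency of the corresponding term is
\[
H_y(x)-\eta u_y=H_{y_0}(x)+u_J(\omega\cdot\xi(x)-\eta)+O(1/T).
\]
If $\delta>1/T$, the main terms are $(2T)^{-1}$-separated as $J$ varies. If $\delta=1/T$, only $O(1)$ of the sets $Y_J$ are nonempty. Choose a Schwartz function $w\ge\chi_{[0,1]}$ with $\hat w$ compactly supported. Lemma \ref{l:orth}(i), applied in each row, bounds the contribution of $\Sigma$ by a constant times
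\begin{equation}\label{e:blocks}
\sum_J\int_\R w\Big(\frac{t-\inf I}T\Big)\|\chi_\Sigma(W_tA)\chi_{Y_J}\|_\infty^2\,dt\sum_{y\in Y_J}|c_y|^2 .
\end{equation}

For $y\in Y_J$ we have
\[
H_y=(H_{y_0}+u_J\,\omega\cdot\xi)+(u_y-u_J)\eta+T^{-1}\Psi_y,
\]
where $\Psi_y=T(u_y-u_J)(\omega\cdot\xi-\eta)+Te_y$. The first term depends only on the row and the second only on the column, so they do not affect the norm. Move a point of $\xi(\Sigma)$ to the origin, and dilate the coordinate $\omega\cdot\xi$ by the factor $\max\{1,1/\delta\}$. In the new variables $\Sigma$ lies in a fixed bounded set and $(\Psi_y)$ is a bounded family. By Lemma \ref{l:osc},
\[
\|\chi_\Sigma(W_tA)\chi_{Y_J}\|_\infty^2\lc(1+|t|/T)^n .
\]
Hence \eqref{e:blocks} is $\lc T(L/T)^n\sum_y|c_y|^2$.
\end{proof}

The main result of this section is modelled on the argument of \cite{Wol}. In the proof, the column $y_0$ is the stem of the hairbrush, and the sets $Y_\omega$ are the planes through it.

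\begin{theorem}\label{t:hair}
Let $1\le T\le L$ and $r_0\le T^{-1/2}$. Let $I\subset[0,L]$ be an interval of length $T$. Let $I^*$ be an interval such that $T/2\le|t-s|\le5T$ for all $t\in I$ and $s\in I^*$. Let $A$ be a matrix with column set $Y$, any row set, and $\|A\|_\infty\le2$.

Let $F_t$ be $X\times Y$ matrices such that, for $t\in I$ and $\kappa\in\D_{r_0}$,
\begin{equation}\label{e:adm}
F_t\chi_\kappa=G_{t,\kappa}(W_tA)\chi_\kappa,\qquad G_{t,\kappa}G_{t,\kappa}^*\le K_t,
\end{equation}
where $G_{t,\kappa}$ and $K_t$ are bounded and measurable in $t$. Then $B=\int_IW_{-t}F_t\,dt$ satisfies
\[
\int_{I^*}\CC_{r_0}(W_sB)\,ds\lc L^nT^{2-n}\log L\sum_{r\ge r_0}r^{1-n}\int_I\sup_{\mu\in\R^n}\big\|E_r(K_t)^{1/2}e^{i\mu\cdot x}W_tB\big\|_2^2\,dt .
\]
\end{theorem}

\begin{proof}
We have $\CC_{r_0}(W_sB)=\sum_\kappa\sum_{y_0,y\in\kappa}|k_s(y,y_0)|^2$, where
\[
k_s(y,y_0)=\inn{(W_sB)_y}{(W_sB)_{y_0}}.
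\]
Fix $\kappa$ and $y_0\in\kappa$. Write $G_t=G_{t,\kappa}$ and $S_t=(W_tB)_{y_0}$. By \eqref{e:adm},
\begin{equation}\label{e:k}
k_s(y,y_0)=\int_I\big\langle(W_tA)_y,\,G_t^*e^{i(t-s)(H_y-H_{y_0})}S_t\big\rangle\,dt .
\end{equation}

Put $u_y=\max\{|y-y_0|,1/T\}$. For $\gamma=2^j/T$ with $j\ge0$, consider the columns $y\in\kappa$ with $\gamma/2<u_y\le\gamma$, and set $Z=T\gamma$. If there are any such columns, then $1\le Z\lc1/r_0$, because $Tr_0^2\le1$. So we can choose $r\ge r_0$ with $r\approx1/Z$. Each $r$ arises from $O(1)$ values of $\gamma$.

Let $\Omega$ be a maximal $1/Z$-separated set of unit vectors. Partition the columns under consideration into sets $Y_\omega$, $\omega\in\Omega$, on which \eqref{e:ray} holds.

Insert \eqref{e:lin} in \eqref{e:k}, and expand $e^{i(t-s)e_y(x)}$ by \eqref{e:sep} in the variables $((t-s)/T,x)$. For $\mu=(\mu_0,\mu')$ and $v\in\R$ put
\[
g_{\mu,\omega}(t,v)=e^{i\mu_0t/T}G_t^*e^{iv\,\omega\cdot\xi}e^{i\mu'\cdot x}S_t\quad\text{if } Z/4\le|v|\le5Z,
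\]
and $g_{\mu,\omega}(t,v)=0$ otherwise. Since $Z/4\le|t-s|u_y\le5Z$, we get for $y\in Y_\omega$ and $s\in I^*$
\[
|k_s(y,y_0)|^2\lc\sum_\mu w_\mu|h_{\mu,y}(su_y)|^2,
\]
where
\[
h_{\mu,y}(v)=\int_I\inn{(W_tA)_y}{g_{\mu,\omega}(t,tu_y-v)}\,dt .
\]
The Fourier transform of $h_{\mu,y}$ at $\eta$ is
\[
\int_I\inn{e^{-it\eta u_y}(W_tA)_y}{\hat g_{\mu,\omega}(t,\eta)}\,dt,
\]
where $\hat g_{\mu,\omega}$ is the transform in $v$. Apply the dual form of Lemma \ref{l:cor} for each $\eta$, and then Plancherel's theorem. This gives
\begin{equation}\label{e:plane}
\sum_{y\in Y_\omega}\int_\R|h_{\mu,y}(su_y)|^2ds\lc\gamma^{-1}T(L/T)^n\log L\int_I\int_\R\|g_{\mu,\omega}(t,v)\|^2dv\,dt .
\end{equation}

We now sum over $\omega$. Let $\varsigma$ be length measure on the segments $\{v\omega:Z/4\le|v|\le5Z\}$, $\omega\in\Omega$, counted with multiplicity. It gives mass $O(1)$ to each unit ball. We claim that for every vector $b$,
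\begin{equation}\label{e:sieve}
\int\|G_t^*e^{iz\cdot\xi}b\|^2d\varsigma(z)\lc Z^n\sum_{\mu''}w_{\mu''}\big\|E_r(K_t)^{1/2}e^{i\mu''\cdot x/r}b\big\|^2 .
\end{equation}

To see this, let $x_\sigma$ be the centre of $\sigma\in\D_r$. For $x\in\sigma$, expand $e^{iz\cdot(\xi(x)-\xi(x_\sigma))}$ by \eqref{e:sep} in the variables $(z/Z,(x-x_\sigma)/r)$. Then $G_t^*e^{iz\cdot\xi}b$ becomes a combination, with summable coefficients, of unimodular functions of $z$ multiplied by sums of the form
\[
\sum_{\sigma\in\D_r}c_\sigma e^{iz\cdot\xi(x_\sigma)}G_t^*\chi_\sigma e^{i\mu''\cdot x/r}b,\qquad|c_\sigma|\le1 .
\]
The points $\xi(x_\sigma)$ are $c/Z$-separated. Also $\sum_\sigma\|G_t^*\chi_\sigma b'\|^2\le\inn{E_r(K_t)b'}{b'}$ for every vector $b'$. So \eqref{e:sieve} follows from Lemma \ref{l:orth}(ii).

Since $\gamma^{-1}Z^n\approx Tr^{1-n}$, estimates \eqref{e:plane} and \eqref{e:sieve} give
\begin{multline*}
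\sum_{\gamma/2<u_y\le\gamma}\int_{I^*}|k_s(y,y_0)|^2ds\\
\lc L^nT^{2-n}r^{1-n}\log L\sum_{\mu,\mu''}w_\mu w_{\mu''}\int_I\big\|E_r(K_t)^{1/2}e^{i(\mu'+\mu''/r)\cdot x}(W_tB)_{y_0}\big\|^2dt .
\end{multline*}
The modulations and their weights do not depend on $y_0$ or $\kappa$. Summing over $y_0$, $\kappa$ and $\gamma$ completes the proof.
\end{proof}

\subsection{Comparison of block sizes}
After averaging in time, the exponent $n$ in \eqref{e:triv} improves to $n-1$ at scales above $T^{-1/2}$.

\begin{lemma}\label{l:growth}
Let $1\le T\le L$, $r_0\le T^{-1/2}$ and $r\ge r_0$. For every matrix $B$ and every interval $I$ of length $T$,
\[
\int_I\ZZ_r(W_tB)\,dt\la\frac1{r_0T^{1/2}}\Big(\frac r{r_0}\Big)^{n-1}\int_{2I}\ZZ_{r_0}(W_tB)\,dt .
\]
\end{lemma}

\begin{proof}
Let $r_1$ be the largest dyadic number not exceeding $T^{-1/2}$. For $r\le r_1$ the lemma follows from \eqref{e:triv}. Let $r>r_1$. By \eqref{e:triv} and transposition, it suffices to prove
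\begin{equation}\label{e:g}
\int_I\RR_r(W_tB)\,dt\la(r/r_1)^{n-1}\int_{2I}\ZZ_{r_1}(W_tB)\,dt .
\end{equation}

Choose a Schwartz function $\psi\ge0$ with $\psi(0)>0$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Put $\beta=L^\eps/T$. Let $w$ be the convolution of $\beta\psi(\beta\,\cdot)$ with the indicator function of the concentric interval $\frac32I$. Then $w\lc1$ everywhere, $w\gtrsim1$ on $I$, and $\operatorname{supp}\hat w\subset[-\beta,\beta]$.

For a cube $\sigma$ put $k_\sigma(t,y,y')=\inn{\chi_\sigma(W_tB)_y}{(W_tB)_{y'}}$. Then
\[
\RR_r(W_tB)=\sum_{\sigma\in\D_r}\sum_{y,y'}|k_\sigma(t,y,y')|^2 .
\]
Fix $y,y'$ and let $\gamma=|y-y'|$. Let $\rho$ be the least dyadic number in $[r_1,r]$ with $\rho\gamma\ge r_1^2$, and let $\rho=r$ if there is none. We claim that for $\sigma\in\D_r$,
\begin{equation}\label{e:pair}
\int w|k_\sigma|^2dt\lc L^\eps(r/r_1)^{n-1}\sum_{\sigma'\in\D_\rho,\ \sigma'\subset\sigma}\int w|k_{\sigma'}|^2dt .
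\end{equation}

This is trivial if $\rho=r$. Otherwise $\beta\lc L^\eps\rho\gamma$. The frequencies of $k_{\sigma'}$ are values of $H_y-H_{y'}$ on $\sigma'$. By \eqref{e:phi}, this function has gradient $O(\gamma)$, and its derivative in the direction of $y-y'$ is at least $\gamma/2$. So it takes values in a given interval of length $O(L^\eps\rho\gamma)$ on only $O(L^\eps(r/\rho)^{n-1})$ of the cubes $\sigma'$. Lemma \ref{l:orth}(i) gives \eqref{e:pair}.

Now sum \eqref{e:pair} over $\sigma,y,y'$. The pairs with $\rho=r_1$ contribute at most $\RR_{r_1}(W_tB)$ to the integrand on the right. If $\rho>r_1$, then $\gamma<r_1$, so $y$ and $y'$ lie in equal or adjacent cubes of $\D_{r_1}$. For each such $\rho$, H\"older's inequality gives
\[
\sum_{\sigma'\in\D_\rho}\sum_{|y-y'|<r_1}|k_{\sigma'}|^2\lc\sum_{\sigma'\in\D_\rho}\sum_{\kappa\in\D_{r_1}}\|\chi_{\sigma'}(W_tB)\chi_\kappa\|_4^4\le\CC_{r_1}(W_tB).
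\]
There are $O(\log L)$ values of $\rho$. Therefore
\[
\int_I\RR_r(W_tB)\,dt\la(r/r_1)^{n-1}\int_\R w(t)\ZZ_{r_1}(W_tB)\,dt .
\]

It remains to remove the tail of $w$. For $t\notin2I$ and every $k$, we have $w(t)\le C_k(\beta\operatorname{dist}(t,I))^{-k}$. For $s\in I$, Lemma \ref{l:osc} and \eqref{e:triv} give
\[
\ZZ_{r_1}(W_tB)\lc(1+|t-s|)^{2n}r_1^{-n}\ZZ_{r_1}(W_sB).
\]
Taking $k$ large in terms of $\eps$, we see that the integral over $\R\setminus2I$ is $\lc\int_I\ZZ_{r_1}(W_sB)\,ds$. This proves \eqref{e:g}.
\end{proof}

\section{Local smoothing on Schatten classes}\label{s:4}

\subsection{A decomposition of the identity}
We shall split a test matrix into pieces with a definite concentration on row blocks and on column blocks. The splitting has to preserve the factorization \eqref{e:adm}. This is the purpose of property (iii) below.

Let $M$ be the power of $2$ with $L^\eps\le M<2L^\eps$. Given $r_0\ge L^{-1}$, put
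\[
\S=\{r_0\}\cup\{M^{-j}:j\ge0,\ M^{-j}>r_0\}.
\]
Then $\#\S\lc1$.

\begin{lemma}\label{l:dec}
Let $P$ be a projection on $\ell_2(X)$, and let $1\le D\lc L^n$ be a matrix on $\ell_2(X)$. Then $1=\sum_\iota V_\iota$, where the number of terms is $\la1$. Each $V=V_\iota$ is a contraction, and there are numbers $\nu_r=\nu_r(\iota)>0$ such that
\begin{itemize}
\item[(i)] $\|E_r(VPV^*)\|_\infty\le\nu_r$ for $r\in\S$;
\item[(ii)] $\sum_{\sigma\in\D_r}\rank(\chi_\sigma VP)\le2\nu_r^{-1}\tr P$ for $r\in\S$;
\item[(iii)] $\chi_\sigma VDV^*\chi_\sigma\lc\chi_\sigma D\chi_\sigma$ for $\sigma\in\D_{r_0}$.
\end{itemize}
The index set and the numbers $\nu_r(\iota)$ do not depend on $(P,D)$, and $V_\iota$ is a Borel function of $(P,D)$.
\end{lemma}

\begin{proof}
Start with $V=1$ and go through the scales $r\in\S$ in decreasing order. At scale $r$, write $1=\sum_jf_j$, where
\[
f_j=\chi_{[2^j,2^{j+1})}(E_r(D)),\qquad 0\le j\lc\log L.
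\]
Split each $f_j$ into spectral projections $e\le f_j$ of $f_jE_r(VPV^*)f_j$. Use the intervals $(\nu/2,\nu]$ for dyadic $\nu\in(r^n,1]$, together with the interval $[0,r^n]$, for which we set $\nu=r^n$. For each choice of $e$, replace $V$ by $eV$ and record $\nu_r=\nu$.

At the end we have $O((C\log L)^{2\#\S})$ products $V=e_k\cdots e_1$, and their sum is $1$.

The projection $e$ chosen at scale $r$ commutes with $\chi_\sigma$ for $\sigma\in\D_r$, and so do all later projections. Thus (i) holds after the step at scale $r$ and is preserved by the later steps. If $\nu_r>r^n$, the sum in (ii) is at most $\tr e\le2\nu_r^{-1}\tr P$. If $\nu_r=r^n$, each of its $r^{-n}$ terms is at most $\tr P$.

Finally, let $v$ be supported in one cube of $\D_r$, and let $e\le f_j$ be the projection chosen at scale $r$. Then $ev$ is supported in the same cube, and
\[
\inn{Dev}{ev}=\inn{E_r(D)ev}{ev}\le2^{j+1}\|f_jv\|^2\le2\inn{E_r(D)v}{v}=2\inn{Dv}{v}.
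\]
Apply this successively to the factors of $V^*=e_1\cdots e_k$, beginning with a vector supported in a cube of $\D_{r_0}$. We obtain (iii) with the constant $2^{\#\S}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:LS}}
We may assume that $L\ge4$ is a power of $2$. Suppose first that $\|A\|_\infty\le1$. Write $A_t=W_tA$ and fix $\alpha\ge1$. Define
\[
P_t=\chi_{(\alpha,\infty)}(|A_t^*|),\quad Q_t=\chi_{(\alpha,\infty)}(|A_t|),\quad N=\int_0^L\tr P_t\,dt,\quad\Theta=L^n\alpha^{-2}.
\]
The main point is the distributional estimate
\begin{equation}\label{e:dist}
\alpha^2N\la\Theta^{\frac2{n+1}}\|A\|_2^2 .
\end{equation}
We may assume $N>0$. Then $\Theta\gtrsim1$ by Lemma \ref{l:osc}.

\smallskip
\emph{Step 1: a Whitney decomposition in time.}
For a matrix function $F$ and an interval $I$, put $B_I(F)=\int_IW_{-t}F_t\,dt$. If $\|F_t\|_2^2\le\tr P_t$ for all $t$, then
\begin{equation}\label{e:L2}
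\sum_{|I|=T}\|B_I(F)\|_2^2\le TN,
\end{equation}
where the sum is over the dyadic intervals of length $T$ in $[0,L)$.

Let
\[
F_t^0=P_t|A_t^*|^{-1}A_t=A_t|A_t|^{-1}Q_t.
\]
This is a partial isometry with left support $P_t$ and right support $Q_t$. We have
\[
\alpha N\le\int_0^L\inn{A_t}{F^0_t}\,dt\le\|A\|_2\|B_{[0,L)}(F^0)\|_2 .
\]
So \eqref{e:dist} will follow from $\|B_{[0,L)}(F^0)\|_2^2\la\Theta^{2/(n+1)}N$.

For dyadic intervals in $[0,L)$ of the same length $T\ge1$, write $I\sim I'$ if they are neither equal nor adjacent but their parents are adjacent. Each $I$ has $O(1)$ such partners, at distance $T$ or $2T$. The square $[0,L)^2$ is the disjoint union of the squares $I\times I'$ with $I\sim I'$ and of the products of equal or adjacent unit intervals. By \eqref{e:L2}, the latter contribute $O(N)$ to $\|B_{[0,L)}(F^0)\|_2^2$.

It is therefore enough to fix a dyadic $T_0$ and prove
\begin{equation}\label{e:goal}
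|\beta(F^0,F^0)|\la\Theta^{\frac2{n+1}}N,
\end{equation}
where $\beta$ is the Hermitian form
\[
\beta(F,F')=\sum_{I\sim I',\ |I|=T_0}\int_{I'}\inn{W_sB_I(F)}{F'_s}\,ds .
\]

\smallskip
\emph{Step 2: regular pieces.}
Let $r_0$ be the largest dyadic number not exceeding $T_0^{-1/2}$. For each $t$, apply Lemma \ref{l:dec} to $(P_t,A_tA_t^*+1)$ on $\ell_2(X)$ and to $(Q_t,A_t^*A_t+1)$ on $\ell_2(Y)$. This writes $F^0$ as a sum of $\la1$ pieces
\[
F_t=V_tF_t^0V_t'^*,\qquad \|F_t\|_2^2\le\tr P_t.
\]
Each piece has parameters $\nu_r$ (for $V_t$) and $\nu_r'$ (for $V_t'$) that do not depend on $t$. Put
\[
\Lambda(F)=\max_{r\in\S}\,(r_0/r)^{n-1}\max\{\nu_r,\nu_r'\}.
\]
It suffices to prove \eqref{e:goal} with $\beta(F,F')$ on the left, for two pieces $F$ and $F'$. As $\beta$ is Hermitian, we may assume
\[
\Lambda:=\Lambda(F)\le\Lambda(F').
\]

We check that $F$ satisfies \eqref{e:adm}. Let $A^\sharp$ be the matrix obtained by appending to $A$ the rows of the $Y\times Y$ identity matrix, all with position $0$. Then $\|A^\sharp\|_\infty\le2$ and $(W_tA^\sharp)^*W_tA^\sharp=A_t^*A_t+1$. By Lemma \ref{l:dec}(iii),
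\[
\|A_tV_t'^*\chi_\kappa v\|\lc\|(W_tA^\sharp)\chi_\kappa v\|
\]
for all $\kappa\in\D_{r_0}$ and all vectors $v$. Hence
\[
A_tV_t'^*\chi_\kappa=C_{t,\kappa}(W_tA^\sharp)\chi_\kappa,\qquad\|C_{t,\kappa}\|_\infty\lc1 .
\]
Using the Moore--Penrose inverse, we can take $C_{t,\kappa}$ measurable in $t$. So \eqref{e:adm} holds with $A^\sharp$ in place of $A$ and
\[
G_{t,\kappa}=V_tP_t|A_t^*|^{-1}C_{t,\kappa},\qquad K_t=C\alpha^{-2}V_tP_tV_t^*.
\]
In the same way, the transpose of $F$ satisfies \eqref{e:adm}, with $K_t$ the transpose of $C\alpha^{-2}V_t'Q_tV_t'^*$.

\smallskip
\emph{Step 3: a closed system of inequalities.}
Write $B_I=B_I(F)$. For dyadic $T$ with $1\le T\le T_0$, define $a(T)\ge0$ by
\[
a(T)^2\Lambda N=\max_{r\ge r_0}\,(r_0/r)^{n-1}\sum_{I\sim I',\ |I|=T}\int_{I'}\ZZ_r(W_sB_I)\,ds .
\]
Set
\[
b=\max\Big\{1,\ \max_{T\le T_0}\min\{a(T),T^2\}\Big\}.
\]
We shall prove
\begin{equation}\label{e:sys}
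a(T)^2\la\Theta\,T_0^{n/2}\,T^{3/2-n}\,b\qquad(1\le T\le T_0).
\end{equation}

Fix $r\ge r_0$, and let $\Gamma_t=E_r(V_tP_tV_t^*)$. There is $r'\in\S$ with $r\le r'\le Mr$, so Lemma \ref{l:dec}(i) gives
\[
\|\Gamma_t\|_\infty\la\Lambda_r:=(r/r_0)^{n-1}\Lambda.
\]
Since $\tr\Gamma_t\le\tr P_t$, we also have $\int_0^L\|\Gamma_t\|_2^2\,dt\la\Lambda_rN$.

For a matrix $S$, put $q_t(S)=\sup_\mu\|\Gamma_t^{1/2}e^{i\mu\cdot x}S\|_2$. This is a seminorm. Because $\Gamma_t$ is block diagonal,
\[
q_t(S)^2\le\min\big\{\|\Gamma_t\|_\infty\|S\|_2^2,\ \|\Gamma_t\|_2\,\RR_r(S)^{1/2}\big\}.
\]
Use the first bound with \eqref{e:L2}, and the second with the Cauchy--Schwarz inequality and the definition of $a$. For $T'\le T_0$ this gives
\begin{equation}\label{e:q}
\sum_{J\sim J',\ |J|=T'}\int_{J'}q_t(W_tB_J)^2dt\la\Lambda_rN\min\{T'^2,a(T')\}\le\Lambda_rNb .
\end{equation}
By the first bound, the corresponding sum over equal or adjacent unit intervals $J,J'$ is $\la\Lambda_rN$.

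Now let $|I|=T\le T_0$ and $t\in I$. Restricting the Whitney decomposition to $I\times I$ writes $B_I$ as a sum of $O(\log L)$ matrices $B_J$. In each term, $t$ lies in an interval $J'$ such that either $J\sim J'$, or $J,J'$ are equal or adjacent unit intervals. Therefore
\[
\sum_{|I|=T}\int_Iq_t(W_tB_I)^2dt\la\Lambda_rNb .
\]

Apply Theorem \ref{t:hair} with $I^*=2I'$, and note that $r^{1-n}\Lambda_r=r_0^{1-n}\Lambda$. We obtain
\[
\sum_{I\sim I',\ |I|=T}\int_{2I'}\CC_{r_0}(W_sB_I)\,ds\la\Theta\,T^{2-n}r_0^{1-n}\Lambda Nb .
\]
The definitions of $\Lambda$ and $a(T)$ are symmetric in rows and columns. Hence the transposed argument gives the same bound for $\RR_{r_0}$. Lemma \ref{l:growth} now yields
\[
a(T)^2\la\Theta\,T^{3/2-n}r_0^{-n}\,b,
\]
which is \eqref{e:sys}.

\smallskip
\emph{Step 4: solving the system.}
We first show that
\begin{equation}\label{e:b}
b^{(2n+1)/4}\la\Theta\,T_0^{n/2}.
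\end{equation}
This is clear if $b=1$. Otherwise there is $T\le T_0$ with $b\le a(T)$ and $b\le T^2$. Then \eqref{e:sys} gives $b^2\la\Theta T_0^{n/2}b^{3/4-n/2}\,b$, which is \eqref{e:b}.

Put $\ell=|\beta(F,F')|/N$. By \eqref{e:L2}, $\ell\lc T_0$.

Choose $r\in\S$ at which the maximum defining $\Lambda(F')$ is attained. We may assume that it is attained by the row parameter of $F'$, which we call $\nu$; the other case is the transposed one. By H\"older's inequality and Lemma \ref{l:dec}(ii),
\[
\sum_{\sigma\in\D_r}\|\chi_\sigma F_s'\|_{4/3}^{4/3}\le\Big(\sum_{\sigma\in\D_r}\rank(\chi_\sigma F_s')\Big)^{1/3}\|F_s'\|_2^{4/3}\lc\nu^{-1/3}\tr P_s .
\]
Another application of H\"older's inequality gives
\[
(\ell N)^4\lc\frac{N^3}\nu\sum_{I\sim I',\ |I|=T_0}\int_{I'}\RR_r(W_sB_I)\,ds\le\frac{\Lambda}{\Lambda(F')}\,a(T_0)^2N^4\le a(T_0)^2N^4 .
\]
Combining this with \eqref{e:sys} and \eqref{e:b}, we find
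\[
\ell^4\la\Theta\,T_0^{(3-n)/2}\,b\la\Theta^{\frac{2n+5}{2n+1}}\,T_0^{-c_n},\qquad c_n=\frac{2n^2-9n-3}{2(2n+1)} .
\]

Here we use $n\ge5$, which gives $c_n>0$. Since $\ell\lc T_0$, it follows that
\[
\ell^{4+c_n}\la\Theta^{\frac{2n+5}{2n+1}}.
\]
As $4+c_n=\frac{n+1}2\cdot\frac{2n+5}{2n+1}$, this says that $\ell\la\Theta^{2/(n+1)}$. We have proved \eqref{e:goal}, and with it \eqref{e:dist}.

\smallskip
\emph{Step 5: interpolation.}
Let $p_0=2+\frac4{n+1}$. Estimate \eqref{e:dist} reads
\[
\alpha^{p_0}N\la L^{\frac{2n}{n+1}}\|A\|_2^2.
\]
Sum it over the $O(\log L)$ dyadic values $1\le\alpha\lc L^{n/2}$. The singular values not exceeding $1$ contribute at most $L\|A\|_2^2$. Hence
\[
\frac1L\int_0^L\|W_tA\|_{p_0}^{p_0}\,dt\la L^{\frac{n-1}{n+1}}\|A\|_2^2\qquad(\|A\|_\infty\le1).
\]
Note that $\frac{n-1}{n+1}=p_0\lambda_{n+1}(p_0)$.

Apply this to partial isometries, and use the formula $A=\int_0^\infty v\,\chi_{(s,\infty)}(|A|)\,ds$, where $A=v|A|$. We see that $A\mapsto(W_tA)_t$ maps the Lorentz--Schatten class $S_{p_0,1}$ into $L_{p_0}([0,L],dt/L;S_{p_0})$ with norm $\la L^{\lambda_{n+1}(p_0)}$.

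At $p=2$ this map is an isometry. At $p=\infty$ its norm is $O(L^{n/2})$ by Lemma \ref{l:osc}. As a function of $1/p$, the exponent $\lambda_{n+1}(p)$ is affine on $[0,1/p_0]$ and on $[1/p_0,1/2]$, with values $n/2$ at $0$ and $0$ at $1/2$. Real interpolation of noncommutative $L_p$ spaces \cite{PX} gives the theorem for $p\ne p_0$. Interpolating between exponents close to $p_0$ on either side gives it for $p=p_0$. \qed

\section{Bochner--Riesz means on quantum tori}\label{s:5}

\subsection{Bochner--Riesz Schur multipliers}
We pass from local smoothing to Bochner--Riesz bounds by the usual Fourier inversion in the normal variable.

\begin{theorem}\label{t:schur}
Let $d\ge6$, $1\le p<\infty$ and $\lambda>\lambda_d(p)$. For all finite sets $X,Y$ with positions in $\R^d$,
\[
\big\|[(1-|x-y|^2)_+^\lambda A_{xy}]\big\|_p\le C_{d,p,\lambda}\|A\|_p .
\]
\end{theorem}

\begin{proof}
A symbol $g(x-y)$ with $\hat g\in L_1(\R^d)$ is a superposition of the isometric multipliers $e^{iz\cdot x}e^{-iz\cdot y}$, so it is bounded on every Schatten class. This covers $p=1$, where $\lambda>\frac{d-1}2$. By duality we may assume $2\le p<\infty$.

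Write $n=d-1$ and $\xi=(\xi',\xi_d)$. Choose $\phi$ satisfying \eqref{e:phi} and equal to $(1-|\xi'|^2)^{1/2}$ near $0$. After a smooth partition of unity and a rotation, it suffices to consider symbols
\[
g(\xi)\,h(\phi(\xi')-\xi_d),\qquad h(u)=u_+^\lambda\chi(u),
\]
where $\chi\in C_c^\infty(\R)$ and $g\in C_c^\infty(\R^d)$ is supported in $|\xi'|<1$. We have $|\hat h(t)|\lc(1+|t|)^{-1-\lambda}$.

Sort the rows and columns according to which unit lattice cube of $\R^n$ contains $x'$ or $y'$. The symbol vanishes outside $3^n$ block diagonals, so it is enough to treat one block. After translating $\phi$, which preserves \eqref{e:phi}, we may assume $x',y'\in[0,1)^n$.

The multiplier $e^{-it(x_d-y_d)}$ is an isometry. So the norm to be estimated is
\[
\lc\int_\R|\hat h(t)|\,\|W_tA\|_p\,dt\lc\sum_{L=1,2,4,\dots}L^{-\lambda}\Big(\frac1L\int_{-L}^L\|W_tA\|_p^p\,dt\Big)^{1/p}.
\]
Negative times reduce to positive ones by complex conjugation. By Theorem \ref{t:LS}, the series is $\lc\|A\|_p$.
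\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Sufficiency follows from the F{\o}lner argument that transfers Schur multipliers to Fourier multipliers; compare \cite{NR,CXY}.

Let $f=\sum_m\hat f(m)U^m$ be a polynomial, acting by left multiplication on $L_2(\T^d_\theta)$. In the orthonormal basis $(U^m)$, its $(m,m')$ entry is $\hat f(m-m')$ times a unimodular constant that does not depend on $f$. Let $f^{(k)}$ be the submatrix indexed by $m,m'\in\{1,\dots,k\}^d$.

Every diagonal entry of $(f^*f)^j$ equals $\tau((f^*f)^j)$. Outside a boundary layer of bounded width, these entries agree with those of $(f^{(k)*}f^{(k)})^j$. Since $\|f^{(k)}\|_\infty\le\|f\|_\infty$, the Weierstrass theorem gives
\[
\lim_{k\to\infty}k^{-d}\|f^{(k)}\|_p^p=\tau(|f|^p).
\]

Give the index $m$ the position $m/R$. Then $(\B_R^\lambda f)^{(k)}$ is the image of $f^{(k)}$ under the Schur multiplier of Theorem \ref{t:schur}. Letting $k\to\infty$ proves the uniform bound for polynomials. The bound for general $f$ and the convergence follow by density. For matrix coefficients the proof is the same, with each position repeated.

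For necessity we transfer to the commutative torus, in the spirit of \cite{Ric}. By a theorem of Hardy and Littlewood \cite{HL}, there are positive integers $N_j$ such that $N_j^2\theta_{kl}\to0$ modulo $1$, simultaneously for all $k,l$. For a trigonometric polynomial $f=\sum_mc_me^{2\pi im\cdot x}$ on $\T^d$, put
\[
f_j=\sum_mc_mU^{N_jm}.
\]
The phases that arise in products of the $U^{N_jm}$ tend to $1$. So the moments of $f_j^*f_j$ converge to those of $|f|^2$. As $\|f_j\|_\infty\le\sum_m|c_m|$, we get $\|f_j\|_p\to\|f\|_p$.

Moreover, $\B^\lambda_{N_jR}(f_j)=(\B_R^\lambda f)_j$. Hence uniform boundedness on $L_p(\T^d_\theta)$ implies uniform boundedness on $L_p(\T^d)$. By classical transference \cite{Gra}, it implies boundedness on $L_p(\R^d)$. Herz's theorem \cite{Her} then gives $\lambda>d|\frac1p-\frac12|-\frac12$. This is the condition $\lambda>\lambda_d(p)$ when $\max\{p,p'\}\ge2(d+2)/d$. \qed

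\end{document}
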